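# Localization of tight closure forces quotient singularities in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if tight closure commutes with localization in a normal affine domain of characteristic zero and dimension at least four, then the domain has quotient singularities in codimension two. Hence Smith's sufficient condition for localization, the existence of F-regular finite extensions, is also necessary for polynomial rings in two or more variables over a surface. We also show that tight closure over $\mathbb C$ can be strictly larger than equational tight closure.

*Keywords:* tight closure, localization, quotient singularities. *Subject classification:* 13A35.

&nbsp;

Hochster and Huneke defined tight closure in prime characteristic [HH1] and carried it to characteristic zero by reduction modulo $p$ [HH2]. Smith [S] showed that it commutes with localization whenever the quotients by the minimal primes have F-regular finite extensions. Brenner and Monsky [BM] later found a ring in which it does not. This leaves the question of which rings have the localization property.

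This paper gives a general necessary condition in characteristic zero. In dimension at least four, every singularity of codimension two that is not a quotient singularity makes localization fail. For polynomial rings over surfaces this is an exact converse to Smith's theorem. We also settle a question left open in [HH2], by showing that the two basic notions of tight closure in characteristic zero differ.

Throughout, $K$ is a field of characteristic zero and $R$ is a finitely generated $K$-algebra. A *model* is a flat, finitely generated algebra $R_A$ over a finitely generated subring $A\subset K$, with $R_A\otimes_AK=R$, over which all data under discussion are defined. Subscripts denote base change, and $\kappa$ denotes the residue field of a maximal ideal of $A$. In characteristic $p$ we write $q=p^e$, and $v^q$ is the pull-back of a section or cohomology class $v$ by the Frobenius power $F^e$.

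By definition, $u\in I^*$ if, for some model, $u\in (IR_\kappa)^*$ for all $\kappa$. Similarly, $u$ is in the *equational tight closure* $I^{*\mathrm{eq}}$ if, for some model, $u\in(IR_{A/p})^*$ for all $p\gg0$. One has $I^{*\mathrm{eq}}\subset I^*$. Enlarging $A$ only replaces the fields $\kappa$ by finite extensions, so $u\notin I^*$ if membership fails for every $\kappa$ in one model.

In a localization $R[U^{-1}]$, either closure is the union of the closures in the rings $R_f$, $f\in U$. Thus tight closure *commutes with localization in $R$* exactly when $u\in (IR_f)^*$ always implies $f^ku\in I^*$ for some $k$.

A normal domain has a *quotient singularity* at a height two prime $P$ if its geometric generic surface section transverse to $V(P)$ does. Equivalently, its localization at $P$ is log terminal.

**Theorem 1.** *Suppose that tight closure, or equational tight closure, commutes with localization in $R$. If $Q$ is a minimal prime with $\dim R/Q\ge4$, then the normalization of $R/Q$ has quotient singularities in codimension two.*

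**Theorem 2.** *Let $R=\mathbb C[x,y,z]/(z^2-G(x,y))$, where $G$ is a sextic form whose coefficients are algebraically independent over $\mathbb Q$. Then $I^{*\mathrm{eq}}\ne I^*$ for some $(x,y,z)$-primary ideal $I$.*

The first two lemmas are algebraic reductions.

**Lemma 1.** *The following hold for either closure.*

(a) (Smith) *If each quotient of $R$ by a minimal prime has a finite extension domain in which the closure commutes with localization, then it commutes with localization in $R$.*

(b) *Let $R'$ be the normalization of $R/Q$, for a minimal prime $Q$, and let $f\in R$. If the closure commutes with inverting $f$ in $R$, then it does so in $R'$.*

*Proof.* Membership in the closure can be tested modulo the minimal primes and, for a domain, in any finite extension domain [HH2]. These are the only facts used in [S], so (a) follows.

For (b), choose $d\in R$ that lies in all the other minimal primes and maps to a nonzero element of the conductor of $R/Q$. Suppose that $v\in R'$ lies in $(JR'_f)^*$. Lift $d^2J$ and $d^2v$ to an ideal $I\subset dR$ and an element $u\in dR$. Then $u\in(IR_f)^*$, so $f^ku\in I^*$ for some $k$. Hence $d^2f^kv\in(d^2J)^*$, and we may cancel $d^2$. $\square$

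**Lemma 2.** *Let $f\in R_A$, and let $x,y$ be a regular sequence in $R_A$ with $R_A/(x)$ and $R_A/(x,y)$ flat over $A$. Let $\hat R$ be the $(x,y)$-adic completion of $R_A[1/f]$, and put $U=\operatorname{Spec}\hat R\setminus V(x,y)$. Let $N$ be a finite $\hat R$-module that is locally free on $U$, and let $\eta\in H^1(U,N)$.*

*Then there are an ideal $I\subset R_A$ containing a power of $(x,y)$, an element $u\in R_A$, a Čech representative $\zeta\in N_{xy}$ of $\eta$, and finitely many elements $g_j\in N_y$, $g_j'\in N_x$ with the following properties. For every finitely generated $A$-algebra $\Lambda$ of characteristic $p$, every $c\in R_\Lambda$, and every $q$:*

(i) *if $c\eta^q=0$, then $cu^q\in I^{[q]}R_\Lambda[1/f]$;*

(ii) *if $cu^q\in I^{[q]}R_\Lambda$, then $c\zeta^q=\sum_j\alpha_j\,(g_j^q+g_j'^{\,q})$ with $\alpha_j\in R_\Lambda$. In particular $c\eta^q=0$.*

*Proof.* Represent $\eta$ by $v_0/(xy)^m$. Choose $a$ so that multiplication by $x^a$ and by $y^a$ on $N$ factor through finite free modules, and put $N_q=F^{e*}N_\Lambda$. A free module maps bijectively to its sections over $U_\Lambda$. Therefore $x^{aq}$ and $y^{aq}$ kill the kernel and cokernel of $N_q\to\Gamma(U_\Lambda,N_q)$.

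Set $n=m+2a$, $v=(xy)^{2a}v_0$ and $\zeta=v/(xy)^n$. If $c\eta^q=0$, then $cv_0^q\in(x^{mq},y^{mq})\Gamma(U_\Lambda,N_q)$. Multiplying twice by $(xy)^{aq}$ gives
$$cv^q\in(x^{nq},y^{nq})N_q.\tag{1}$$

Choose $b$ generators of $N$, the first being $v$. The resulting map $R_A^b\to N/(x^n,y^n)N$ is onto after inverting $f$. Let $M$ be its kernel, with generators $\theta_j$. The image of $\theta_j$ in $N$, divided by $(xy)^n$, has the form $g_j+g_j'$. Define
$$\varphi:R_A^b\to R_A,\qquad\varphi(e_i)=x^{n(b-i)}y^{n(i-1)},$$
and put $I=\varphi(M)$ and $u=\varphi(e_1)$.

Equation (1) says that $ce_1\in M^{[q]}$ after inverting $f$. Applying $\varphi^{[q]}$ proves (i). Since $x,y$ is a regular sequence on $R_\Lambda$, the kernel of $\varphi^{[q]}$ is generated by the elements $y^{nq}e_i-x^{nq}e_{i+1}$, which lie in $M^{[q]}$. So $cu^q\in I^{[q]}R_\Lambda$ implies $ce_1=\sum\alpha_j\theta_j^q$, which proves (ii). $\square$

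Call an element $f$ *bad* if there are $I$ and $u$ with $u\in(IR_f)^{*\mathrm{eq}}$ and $f^ku\notin I^*$ for all $k$. Then neither closure commutes with inverting $f$. If $f\in R$ is bad in $R_g$, then $fg$ is bad in $R$.

In Lemmas 3 to 6, $R$ is a normal domain of dimension $d\ge3$ and $P$ is a prime of height two. Fix a regular sequence $x,y$ in $P$, and elements $t_1,\dots,t_{d-2}$ of $R$ that are algebraically independent modulo $P$. We freely invert a nonzero element of $K[t_1,\dots,t_{d-2}]$, both in that ring and in $R$, and call the resulting rings $D$ and $R$. A *configuration* consists of the following data.

* A connected finite étale cover $T\to\operatorname{Spec}D$.
* A finite map $X'\to\operatorname{Spec}R\times_DT$ and a section $Z\subset X'$ over $T$, lying above $V(P)$. We require that $Z$ be open and closed in $V(x,y)$, and that $X'\to\operatorname{Spec}R$ be étale on a punctured neighborhood of $Z$.
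* A projective map $Y\to X'$ that is an isomorphism away from $Z$. We require that $Y$ be smooth over $T$ along the reduced preimage $C$ of $Z$, and that $C$ be a relative simple normal crossings divisor with connected fibers. Its components are smooth families of geometrically connected projective curves, and its nodes are disjoint sections.

Intersection numbers are taken on fibers over $T$. The intersection matrix of the components of $C$ is negative definite. Let $\Gamma$ be their dual graph.

**Lemma 3.** *If $R$ does not have a quotient singularity at $P$, then there is a configuration in which $\Gamma$ contains a cycle or some component has positive genus.*

*Proof.* Consider the geometric generic fiber of $\operatorname{Spec}R\to\operatorname{Spec}D$, a normal surface, at a point above $P$. By the Lefschetz principle we may work over $\mathbb C$. The link of the point has infinite fundamental group. Otherwise its universal cover would be the link of a smooth point [Mu], and the singularity would be a quotient.

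Every closed orientable three-manifold with infinite fundamental group has a finite cover with positive first Betti number (see [AFW]). Such a cover is the link of a normal singularity that is finite over the given one and étale off the point. This cover is algebraic by Artin approximation [Ar]. Normalizing the surface in its function field realizes it at a point $Z$ of a finite cover $X'$.

Resolve $Z$ with simple normal crossings. The first Betti number of its link is $b_1(\Gamma)$ plus twice the sum of the genera of the components [Mu]. All these data are defined over a finite extension of the fraction field of $D$, and they spread out to a configuration. $\square$

Now fix a configuration, a nonzero $f\in D$, and a finite étale cover $T_1\to T_f$. Write $C_1=C\times_TT_1$. Suppose given an exact sequence of vector bundles on $C_1$,
$$0\to V_0\to W_0\to\mathcal O\to0,\tag{2}$$
where $V_0$ is a line bundle of degree zero on each component of each fiber. Choose a model over which all the stated properties and the flatness hypotheses of Lemma 2 hold, and for which each $R_\kappa$ is reduced.

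In characteristic $p$, Frobenius maps the thickened divisor $qC_1$ into $C_1$. Call this map $F_q$.

Let $w_q$ be sections of $F_q^*W_0$ on $(qC_1)_\kappa$. We say that they have *poles of order $O(q)$* if the following holds. Take any discrete valuation ring $O$ with a center on $T_\kappa$ whose fraction field is the function field of a component of $(T_1)_\kappa$, and let $\tau$ be a uniformizer. Take any component $E$ of $C$, and any basis of $W_0$ at the generic point of $E\times_T\operatorname{Spec}O$. Then for some $m$ independent of $q$, the coordinates of $\tau^{mq}w_q$ in the pulled-back basis are regular at the generic point of the closed fiber of $qE\times_T\operatorname{Spec}O$.

**Lemma 4.** *If $f$ is not bad, then for some $\kappa$ there are a nonzerodivisor $c\in R_\kappa$ and, for all $q\gg0$, sections $w_q$ of $F_q^*W_0$ that map to $c$ and have poles of order $O(q)$.*

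*Proof.* We work over $A$. Let $S$ be the completion of the coordinate ring of $X'\times_TT_1$ along $Z$. It is a direct factor of the $(x,y)$-adic completion, so it is finite over $\hat R$ and étale over $U$. Put $\hat Y=Y\times_{X'}\operatorname{Spec}S$. Then $U'=\hat Y\setminus C_1$ is the preimage of $U$.

The fibers of $\hat Y\to\operatorname{Spec}S$ have dimension at most one, so coherent sheaves on $\hat Y$ have no $H^2$. Hence $V_0$ lifts to all thickenings of $C_1$, and by Grothendieck's existence theorem it lifts to a line bundle $V$ on $\hat Y$. For the same reason (2) lifts to $0\to V\to W\to\mathcal O\to0$. Let $\eta$ be the class of this extension, restricted to $U'$. Apply Lemma 2 to $\eta$ and $N=H^0(\hat Y,V)$, obtaining $I$ and $u$. Since $U'\to U$ is finite étale, $F^{e*}N$ is, on $U$, the direct image of $V^q$.

We first show that $u\in(IR_f)^{*\mathrm{eq}}$. Choose an effective combination $H$ of the components with $H\cdot E<0$ for every component $E$. Fix $m\gg0$. For any $j$ and any $m'>m$, the sheaf $V^j(-mH)/V^j(-m'H)$ is filtered by line bundles on components $E$ whose fiber degrees exceed $2g(E)-2$. The theorem on formal functions gives
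$$H^1(\hat Y_{A/p},V^j(-mH))=0$$
for all $p$ and $j$. Some fixed power of $x$ is a section of $\mathcal O(-mH)$, and it therefore kills every $\eta^q$. Lemma 2(i) gives the claim.

As $f$ is not bad, there are $k$, $\kappa$ and a nonzerodivisor $c$ with $cf^{kq}u^q\in I^{[q]}R_\kappa$ for $q\gg0$. Choose sections $\omega_x,\omega_y$ of $W$ over $x\ne0$ and $y\ne0$ that lift $1$ and satisfy $\omega_x-\omega_y=\zeta$. By Lemma 2(ii),
$$w=c\,\omega_y^q+\sum\alpha_j(g_j/f^k)^q=c\,\omega_x^q-\sum\alpha_j(g_j'/f^k)^q\tag{3}$$
is a section of $F^{e*}W$ on $U'_\kappa$ that maps to $c$.

This section extends to $\hat Y_\kappa$. Indeed, take a minimal effective combination $H'$ of the components such that $w$ is a section of $F^{e*}W(H')$. If $H'\neq0$, then $H'\cdot E<0$ for some component $E$ of $H'$. On each fiber of $E$, the bundle $F^{e*}W(H')$ is an extension of line bundles of negative degree. So $w$ vanishes on $E$, contrary to minimality. Let $w_q$ be the restriction of $w$ to $qC_1$.

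It remains to bound the poles. Given $O$ and $E$, let $\mathcal B$ be the local ring of $Y\times_T\operatorname{Spec}O$ at the generic point of the closed fiber of $E$. It is regular with parameters $h,\tau$, where $h$ defines $E$. Let $\mathcal D$ be the completion of $\mathcal B_{(h)}$, and lift the given basis of $W_0$ to a basis of $W\otimes\mathcal D$.

For some $m$, the coordinates of the finitely many sections $\omega_y$ and $g_j/f^k$ lie in $(h\tau)^{-m}\mathcal B+h\mathcal D$. The elements $c$ and $\alpha_j$ map into $\mathcal B$. By (3), the coordinates of $w$ lie in
$$\big((h\tau)^{-mq}\mathcal B+h^q\mathcal D\big)\cap\mathcal D=\tau^{-mq}\mathcal B+h^q\mathcal D.$$
This is the required bound. $\square$

The element $c$ is nonzero in every local ring of $Y_\kappa$ along $C$, because $Y\setminus C$ is étale over $\operatorname{Spec}R$ near $C$. In the next two proofs, once $D$ is fixed, we translate the $t_i$ by general constants so that the origin lies in $\operatorname{Spec}D$ and in each of its reductions. We write $t=t_1$ and, if $d\ge4$, $s=t_2$.

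**Lemma 5.** *The ring $D$ contains an element that is bad in $R$ if either* (a) *$b_1(\Gamma)\ge1$ and $d\ge4$, or* (b) *$b_1(\Gamma)\ge2$.*

*Proof.* Take $f=st$ in case (a) and $f=t$ in case (b), and let $T_1=T_f$. We form $W_0$ by gluing trivial bundles of rank two on the components.

In case (a), choose a node $\nu$ whose removal leaves $\Gamma$ connected, and glue there by $\left(\begin{smallmatrix}s/t&1\\0&1\end{smallmatrix}\right)$. In case (b), choose nodes $\nu,\nu'$ whose joint removal leaves $\Gamma$ connected, and glue there by $\left(\begin{smallmatrix}1/t&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Use the identity at all other nodes. Projection to the second coordinate gives (2).

Suppose $f$ is not bad. The section $w_q$ of Lemma 4 amounts to a function $w_E$ on each $qE$. These satisfy matching conditions on the thickened nodes $qE\cap qE'$. At nodes glued by the identity, $w_{E'}=w_E$. If $\nu$ joins $E_1$ to $E_2$, the condition there is
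$$w_{E_2}=(s/t)^qw_{E_1}+c\ \text{ in case (a)},\qquad w_{E_2}=t^{-q}w_{E_1}\ \text{ in case (b)}.\tag{4}$$
At $\nu'$ the two functions differ by $c$.

Let $(O,\tau)$ be the local ring of $T_\kappa$ at a generic point of $f=0$. For a function $\psi$ on the generic fiber of $qE$, and for $\ell\le q$, put
$$\mu_\ell(\psi)=\sup\{k:\ \tau^{-k}\psi\text{ is regular on }\ell E\times_T\operatorname{Spec}O\}.$$
This is nonincreasing in $\ell$. These schemes are Cohen–Macaulay, so Lemma 4 gives a constant $m$ with
$$\mu_\ell(w_E)\ge-mq\quad\text{for all }E\text{ and all }\ell\le q.\tag{5}$$

Let $b=\max(-E^2)$. We claim that if functions $\psi$ on $qE$ and $\psi'$ on $qE'$ agree at a thickened node, then
$$\mu_{b\ell}(\psi')\le\mu_\ell(\psi)\qquad\text{whenever }b\ell\le q.\tag{6}$$
We may rescale so that $\mu_\ell(\psi)=0$. Modulo $\tau$, the function $\psi$ has some order $j<\ell$ along $E$. Its leading term is a nonzero section of $\mathcal O_E(-jE)$, so it vanishes at the node to order at most $bj$. Hence $\psi$ is nonzero modulo $\tau$ on $\ell E\cap b\ell E'$. The same is then true of $\psi'$, which proves (6).

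Let $r$ be the number of components. Fix $\ell$, and take $q\ge b^{r(m+1)}\ell$.

First let $\tau=t$, and suppose that $\mu_\ell(w_E)<q$ for some $E$. Using (6), travel from $E$ to $E_1$ through nodes glued by the identity, and then cross $\nu$. The term involving $w_{E_1}$ in (4) has negative $\mu$, so adding $c$ does not change its value. We obtain
$$\mu_{b^r\ell}(w_{E_2})\le\mu_\ell(w_E)-q.$$
Doing this $m+1$ times contradicts (5). So $\mu_\ell(w_E)\ge q$ for all $E$.

In case (b) it follows that $c\in(t^q)$ on the thickened node $\ell E\cap\ell E'$ at $\nu'$, over $O$, for all large $q$. By Krull's intersection theorem $c$ vanishes there. This holds for every $\ell$, so $c$ is zero in a local ring of $Y_\kappa$ along $C$, a contradiction.

In case (a), next let $\tau=s$. If $\mu_\ell(w_E)<0$, travel to $E_2$ and cross $\nu$ in the opposite direction. This again lowers $\mu$ by at least $q$, and repetition contradicts (5). So $\mu_\ell(w_E)\ge0$.

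Now localize $T_\kappa$ at a generic point of $s=t=0$. Each $t^{-q}w_E$ is regular in codimension one on $\ell E$, and hence regular. By (4), $c\in(s^q,t^q)$ on $\ell E_1\cap\ell E_2$ at $\nu$. This holds for every $\ell$ and all $q\gg0$, which gives the same contradiction. $\square$

**Lemma 6.** *Suppose that $d\ge4$, that $\Gamma$ is a tree, and that a component $E$ has genus $g\ge1$. Then, after localizing $D$, some element of $D$ is bad in $R$.*

*Proof.* After localizing $D$ and passing to a finite étale cover of $T$, we may choose:

* a finite map $\beta=(\beta_0:\beta_1):E\to\mathbb P^1_T$;
* a section $Z_0\subset E$ lying over $(1:1)$;
* a binary form $\Phi$ over $D$, with $\Phi(1,1)=1$, such that $\beta$ is étale over $\Phi\ne0$.

Let $\tilde T\subset E$ be defined by $t\beta_0=s\beta_1$, and put $f=t\,\Phi(s,t)$. Then $T_1=\tilde T_f$ is finite étale over $T_f$. The Cartier divisor $G=\tilde T\cap Z_0$ on $\tilde T$ maps isomorphically to $V(s-t)\subset T$. On $G$, the function $f$ is a power of $t$.

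Since $\Gamma$ is a tree, contracting the other components gives a retraction $C\to E$. Let $\mathcal P$ be the pull-back to $C\times_T\tilde T$ of $\mathcal O(\Delta-Z_0\times_TE)$, where $\Delta\subset E\times_TE$ is the diagonal. It is canonically trivial over $G$. Define
$$W_0=\{(\sigma,a)\in\mathcal P\oplus\mathcal O:\ \sigma=a\text{ over }G\}.$$
This gives (2) with $V_0=\mathcal P(-G)$.

Suppose $f$ is not bad. Lemma 4 gives sections $\sigma_q$ of $F_q^*\mathcal P$ over $(T_1)_\kappa$ that equal $c$ over $qG$.

Let $\Sigma$ be the base change of $\tilde T$ to the local ring of $T_\kappa$ at a generic point $o$ of $s=t=0$. Its equation shows that $\Sigma$ is regular of dimension two. Its closed fiber $B$ is the whole curve $E_o$. At the point $B\cap G$, regular parameters are $t$, which defines $B$, and an equation $\gamma$ of $G$.

Let $\mathcal A$ be the local ring of $\ell E\times_T\Sigma$ at the generic point of the fiber over $B\cap G$. Fix $\ell$ so large that $c\ne0$ in $\mathcal A$. By the bound on poles, there is an $m$ such that $f^{mq}\sigma_q$ is regular on all of the Cohen–Macaulay scheme $\ell E\times_T\Sigma$.

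Suppose this section vanishes along $kB$. Then $f^{mq}c\in(t^k,\gamma^q)\mathcal A$. Write $c=\gamma^ic_1$ with $c_1\notin\gamma\mathcal A$. Since $t,\gamma$ is a regular sequence, $f^{mq}c_1\in(t^k,\gamma)$ for $q>i$. Modulo $\gamma$, the element $f$ is a power of $t$ and $c_1$ has finite $t$-adic order. Therefore $k=O(q)$.

Take $k$ maximal. Restrict the resulting section of $F_q^*\mathcal P(-kB)$ to $\ell E_o\times B$, and take its leading term along $E_o\times B$. For some $j<\ell$, this is a nonzero section of
$$\mathcal P^q\otimes\big(\mathcal O_{E_o}(-jE)\boxtimes\mathcal O_B(-kB)\big).$$
Pass to the algebraic closure of the residue field of $o$, and let $F_1,F_2$ be the two fiber classes on $E_o\times B$. The zero divisor $\Xi$ of this section satisfies
$$\Xi\equiv q(\Delta-F_1-F_2)+aF_1+bF_2,\qquad 0\le a=O(1),\quad 0\le b=O(q).$$
The class $\Delta-F_1-F_2$ is orthogonal to both fibers and has square $-2g$. So $\Xi^2=-2gq^2+2ab$.

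Write $\Xi=\sum m_i\Xi_i$ with $\Xi_i$ irreducible. If $\Xi_i\cdot F_2=0$, then $\Xi_i$ is a fiber and $\Xi_i^2=0$. Otherwise $m_i\le\Xi\cdot F_2=a$, and $\Xi_i$ dominates a curve of positive genus. Adjunction then gives $\Xi_i^2\ge-(2g-2)(F_1+F_2)\cdot\Xi_i$. Hence
$$-2gq^2+2ab=\Xi^2\ge\sum m_i^2\,\Xi_i^2\ge-a(2g-2)(a+b).$$
This is impossible for large $q$. $\square$

*Proof of Theorem 1.* Suppose that the normalization $R'$ of $R/Q$ does not have a quotient singularity at a height two prime $P$. We may choose the $t_i$ in $R/Q$. By Lemma 3, either Lemma 5(a) or Lemma 6 applies. After clearing denominators, some element of $K[t_1,\dots,t_{d-2}]\subset R/Q$ is bad in $R'$. This contradicts Lemma 1(b). $\square$

A ring has *strongly F-regular type* if the closed fibers of some model are strongly F-regular.

**Corollary.** *If $\dim R\le2$, the following are equivalent.*

(a) *Tight closure commutes with localization in $R[s,t]$.*

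(b) *Tight closure commutes with localization in every polynomial ring over $R$.*

(c) *Each quotient of $R$ by a minimal prime has a finite extension domain of strongly F-regular type.*

(d) *The normalization of each such quotient has only quotient singularities.*

*Proof.* Theorem 1 shows that (a) implies (d). Quotient singularities are log terminal, hence of strongly F-regular type [Ha], so (d) implies (c). That property passes to polynomial rings and their localizations, and it makes every ideal tightly closed. So (c) implies (b) by Lemma 1(a). Finally, (b) includes (a). $\square$

**Corollary.** *Tight closure does not commute with inverting $t$ in the three-dimensional normal domain*
$$K[x,y,z,t]/\big(xyz(x+y+z)+x^6+y^6+z^6\big).$$

*Proof.* The surface defined by this equation in $x,y,z$ has a smooth curve at infinity. It is therefore irreducible with isolated singularities, and so normal. Blowing up the origin gives four lines in general position, with an $A_1$ singularity at each of the six crossings. After resolving these, $\Gamma$ is the subdivided complete graph on four vertices, so $b_1(\Gamma)=3$. Apply the proof of Lemma 5(b) with $D=K[t]$ and $X'=\operatorname{Spec}R$. $\square$

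For Theorem 2 we need the following facts about a general curve of genus two over $\overline{\mathbb F}_p$, with $p$ odd. They are due to Lange and Pauly [LP, Theorem 2 and Propositions 3.1, 4.6] and, for reducedness, to Mochizuki [Mo].

* The moduli space of semistable bundles of rank two with trivial determinant is $\mathbb P^3$.
* The bundles $V$ with $F^*V$ unstable form the zero scheme of four forms of degree $p$. This scheme consists of $\frac23p(p^2-1)$ reduced points.
* Each such $V$ is stable and fits in a sequence $0\to\theta\to F^*V\to\theta^{-1}\to0$ with $\deg\theta=1$. The adjoint map $V\to F_*\theta^{-1}$ is injective, and the tangent space to the zero scheme at $V$ is $\operatorname{Hom}(V,F_*\theta^{-1}/V)$.

*Proof of Theorem 2.* Let $H$ be the scheme over $\mathbb Z[1/2]$ of binary sextics with distinct roots, and let $C_0\to H$ be the associated curve of genus two, with canonical bundle $\omega$. The ring $R$ is the canonical ring of a complex fiber. The moduli spaces above form a $\mathbb P^3$-bundle over $H$.

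Spreading out the generic vector bundle gives an integral scheme $T=\operatorname{Spec}A$, étale over this $\mathbb P^3$-bundle, and a corresponding vector bundle $V$ on $C=C_0\times_HT$. By the hypothesis on the sextic, we can embed $A$ in $\mathbb C$ so that the canonical ring of $C$ is a model of $R$.

Let $\mathcal E$ be the bundle of trace zero endomorphisms of $V$. Let $\partial$ be a nonzero vector field on $T$ over $H$, with Kodaira–Spencer class $\xi\in H^1(C,\mathcal E)$. Shrinking $T$, we may assume that $\xi$ is nonzero on every fiber. Pull $\mathcal E$ back along the ring map $A\to A[\varepsilon]/(\varepsilon^2)$ given by $a\mapsto a+\varepsilon\,\partial a$. Regard the result as a sheaf $J$ on $C$ through the usual inclusion of $A$. We get an extension
$$0\to\mathcal E\to J\to\mathcal E\to0\tag{7}$$
with class $\pm\operatorname{ad}\xi$. Pulling back sections splits (7) as a sequence of $\mathcal O_{C_0}$-modules.

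Let $\eta\in H^1(C,J)$ be the image of $\xi$. Apply Lemma 2, with $f=1$, to $\eta$ and the completion of $\bigoplus_{m\ge0}H^0(C,J\otimes\omega^m)$. This gives $I$ and $u$ such that $x^mu^q\in I^{[q]}R_\Lambda$ if and only if $x^m\eta^q=0$ on $C_\Lambda$.

We show that $u\in I^*$ by working on a geometric closed fiber. Suppose first that all the $F^{e*}V$ are semistable. Then they are globally generated after one fixed twist, and so are the $F^{e*}\mathcal E$. Hence $H^1(F^{e*}\mathcal E\otimes\omega^m)=0$ for a fixed $m$, and $x^m\eta^q=0$.

Otherwise, for large $e$ we have $F^{e*}V=L\oplus L^{-1}$ with $H^1(L^2)=0$. Then $F^{e*}\mathcal E=L^2\oplus\mathcal O\oplus L^{-2}$, and $\xi^q=\xi_0+\xi_-$ with components in the last two summands. The connecting map of the Frobenius pull-back of (7) sends the section $\operatorname{diag}(1,-1)$ to $\pm2\xi_-$. So $\eta^q$ is the image of $\xi_0\in H^1(\mathcal O)$, which is killed by $x^2$. Thus $u\in I^*$.

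Now suppose that $u\in I^{*\mathrm{eq}}$. Then $u\in(IR_{A'/p})^*$ for all $p\gg0$, for some finitely generated $A'\subset\mathbb C$ that we may take smooth over $A$. The reduced F-finite ring $R_{A'/p}$ becomes regular on inverting $x$, so some $x^m$ is a test element [HH3]. Hence $x^m\eta^q=0$ over $A'/p$ for all $q$.

We claim that over $A'/p$ the map
$$H^1(F^{e*}\mathcal E\otimes\omega^m)\to H^1(F^{e*}J\otimes\omega^m)$$
is injective. Pull (7) back along the $e$-th Frobenius of $C_0$ and twist by $\omega^m$. The sequence remains split over $\mathcal O_{C_0}$, so it is injective on $H^1$. The displayed map arises from this one by two flat base changes, namely the relative Frobenius of $T$ over $H$ and $A/p\to A'/p$. This proves the claim. It follows that $x^m\xi^q=0$ for all $q$, on every fiber over $\operatorname{Spec}A'/p$.

The image of $\operatorname{Spec}A'$ in the $\mathbb P^3$-bundle is open and dense. Over a dense open subset of $H$, its complement lies in a family of surfaces of some fixed degree $\delta$. By Bézout's theorem, such a surface contains at most $\delta p^2$ of the $\frac23p(p^2-1)$ points described above. So for $p\gg0$ there is a geometric fiber over $\operatorname{Spec}A'/p$ on which the curve is general and $F^*V$ is unstable.

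On this fiber, reducedness gives $\operatorname{Hom}(V,F_*\theta^{-1}/V)=0$. Therefore
$$H^1(\mathcal End\,V)\to H^1(\mathcal Hom(F^*V,\theta^{-1}))$$
is injective. The sheaf on the right is an extension of $\theta^{-2}$ by $\mathcal O$. The scalar classes map injectively to its $H^1(\mathcal O)$, and hence onto it. Since $\xi$ is nonzero and has trace zero, its image $\bar\xi\in H^1(\theta^{-2})$ is nonzero.

Let $0\to\mathcal O\to\mathcal F\to\theta^2\to0$ be the extension with class $\bar\xi$. Every quotient line bundle of $\mathcal F$ has positive degree, and $\deg\mathcal F=2>2/p$. So $\mathcal F$ is ample by the Hartshorne–Mumford criterion [Hr, Corollary 7.7]. But $x^m\bar\xi^{\,q}=0$ gives a nonzero map $F^{e*}\mathcal F\to\omega^m$ for every $e$, which contradicts ampleness. Thus $u\notin I^{*\mathrm{eq}}$. In particular $I$ is proper, and so it is $(x,y,z)$-primary. $\square$

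The counterexamples of Brenner and Monsky [BM] and of Borevitz, Nader, Sandstrom, Shapiro, Simpson and Zomback [B+] are particular hypersurfaces in characteristic two. The idea of testing localization on a family of surfaces is taken from [BM], as is the use of the Hartshorne–Mumford criterion. The description of tight closure by cohomology classes of vector bundles is Brenner's [B]. Lemma 2 uses the classical passage from modules to Bourbaki ideals, and (6) is a version of Izumi's inequality. Brenner and Katzman [BK] showed that membership in tight closure can vary with the prime. In Theorem 2, by contrast, membership holds on every closed fiber.

Other positive results on localization include those of [AHH], the two-dimensional case in prime characteristic [DT], and Yao's theorem for rings of finite F-representation type [Y]. Hara and Ohkawa [HO] studied that last property for graded surface singularities, where log terminality also plays the dividing role. Our methods do not decide whether dimension four can be lowered to three in Theorem 1. Nor do they decide whether singularities that are not log terminal must obstruct localization in higher codimension.
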